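\documentclass[11pt]{article}
\usepackage{typearea}\typearea{12}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newenvironment{proof}{\par\noindent{\em Proof:}\/ }{\hfill\rule{1.5mm}{3mm}\par\medskip}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Aloc}{\mathfrak{A}_{\rm loc}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\x}{\mathrm{x}}
\newcommand{\y}{\mathrm{y}}
\newcommand{\z}{\mathrm{z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\blk}[1]{\mathsf{#1}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

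\noindent
{\Large\bf Uniqueness of the ground state and an integer twist index
for antiferromagnetic Heisenberg chains of arbitrary spin\par}

\begin{quotation}
\small\noindent
We prove that the infinite antiferromagnetic Heisenberg chain has exactly
one ground state, for every spin $S=\frac12,1,\frac32,\ldots$.
No gap, translation invariance, or other symmetry is assumed of the state.
The theorem allows bond alternation and easy-plane anisotropy, and thus
includes the transition points between different topological phases.
The proof uses the Lee--Yang theorem to show that, in the absence of N\'eel
order, no local observable can distinguish two states of vanishing
excitation energy on a long ring.
Quantum recovery maps then transplant an arbitrary infinite-volume ground
state to a ring at vanishing energy cost.
For $S=1$, the gap theorem of OpenAI now gives Haldane's conjecture in the
strong form that the infinite chain has a unique ground state, and that
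this state is gapped.

For isotropic chains we also lift the $\bbZ_2$ index of Tasaki and Ogata to
an integer. It equals $S$ for the uniform chain and $0$ or $2S$ for the
fully dimerized chains. The gap must therefore close as the bond
alternation is varied, even when $S$ is even and the $\bbZ_2$ index shows no
difference. The existence of the Haldane gap for $S\ge2$ remains open.
\end{quotation}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
According to Haldane \cite{Haldane1983a,Haldane1983b}, the antiferromagnetic
Heisenberg chain has a single disordered ground state, which is gapped for
integer spin $S$ and gapless for half-odd-integer $S$.
This picture contains two mathematical assertions, one on uniqueness and
one on the spectrum.
Uniqueness is easy on finite even rings \cite{LiebMattis}, but this says
little about the infinite chain, where low-lying levels may merge into new
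ground states. It has therefore entered the rigorous theory as a
hypothesis. Affleck and Lieb \cite{AffleckLieb}, for instance, proved that a
half-odd-integer chain is gapless \emph{if} its infinite-volume ground state
is unique.

Complete lists of ground states have mostly been obtained for solvable or
perturbative models. Examples are the $S=\frac12$ XY chain
\cite{ArakiMatsui}, the AKLT chain \cite{AKLT,Matsui1997}, and the
ferromagnetic XXZ chains \cite{KomaNachtergaele}.
For the $S=\frac12$ antiferromagnet, the ground states of rings are known to
converge to an extremal state; see \cite{Ryan} and the references there.
For $S=1$, OpenAI recently gave computer-assisted proofs of a uniform gap in
finite chains \cite{OpenAIPeriodic,OpenAIBoundary}.
Using the machinery and the numerical certificates of that work, Tasaki
proved that the $S=1$ chain has only one \emph{translation-invariant} ground
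state, also in the presence of a very small anisotropy \cite{TasakiTI}.
Uniqueness among all ground states is left open both there and in
\cite{TasakiEquiv}. We know of no earlier uniqueness theorem for the
Heisenberg antiferromagnet with $S\ge\frac32$, even among
translation-invariant states.

A second theme is the topological character of the ground state.
Following an observation of Nakamura and Todo \cite{NakamuraTodo}, Tasaki
defined a $\bbZ_2$ index from the expectation of a local twist operator
\cite{Tasaki2018}. He showed that it equals $(-1)^S$ for integer $S$ if open
chains with boundary fields are uniformly gapped \cite{Tasaki2025}, and that
it agrees with Ogata's index \cite{Ogata2020} for symmetric gapped states
\cite{TasakiEquiv}.
Field theory suggests more. It assigns the angle $\theta=2\pi S(1+\delta)$
to the chain with bond alternation $\delta$, and predicts $2S$ transitions
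as $\delta$ goes from $-1$ to $1$ \cite{AffleckHaldane}.
These have been observed numerically \cite{KitazawaNomura,NakamuraTodo}.
A $\bbZ_2$ index sees only the parity of their number, and forces no
transition at all when $S$ is even.

In this paper we prove uniqueness of the infinite-volume ground state for
every $S$. The proof uses no exact solution and no numerical input, and
applies equally to gapped and gapless chains.
We then construct an integer that refines the twist index and plays the
role of $\theta/2\pi$.

The uniqueness proof has three parts.
First, reflection positivity \cite{DLS,KLS} excludes N\'eel order. This is a
version of an argument of Pitaevskii and Stringari, Shastry, and Momoi
\cite{PS,Shastry,Momoi}.
Second, we pass from single spins to all local observables. If a product of
$k$ spins could distinguish two low-energy states, the norm of a certain
operator depending on a complex field $y$ would have a kink near
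$\operatorname{Re}y^k=0$. The Lee--Yang theorem
\cite{LeeYang,Asano,SuzukiFisher} forbids such a kink.
Third, we show that every ground state of the infinite chain is a limit of
low-energy states of rings. Cutting a chain normally costs an energy of
order one, and we remove this cost with the recovery theorem of Fawzi and
Renner \cite{FawziRenner}.

Section~\ref{S:setting} contains the results, and Sections~\ref{S:proof}
and~\ref{S:index} their proofs. The two classical tools, the Lee--Yang
theorem and Gaussian domination, are proved in the appendices in the forms
we need.

\section{Setting and main results}\label{S:setting}
\subsection{The spin chain and its ground states}
Let $S\in\{\frac12,1,\frac32,\ldots\}$, and let $(S^\x_j,S^\y_j,S^\z_j)$ be
spin-$S$ operators at the sites $j\in\bbZ$.
They generate the algebra $\Aloc$ of local operators, with norm completion
$\mathfrak A$. We study the formal Hamiltonian $H=\sum_jh_j$, where
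\begin{equation}\label{H}
 h_j=J_j\bigl(S^\x_jS^\x_{j+1}+S^\y_jS^\y_{j+1}+\lambda S^\z_jS^\z_{j+1}\bigr)
 +D(S^\z_j)^2,\qquad J_j=1-(-1)^j\delta,
\end{equation}
and
\begin{equation}\label{range}
 0<\lambda\le1,\qquad D\ge0,\qquad -1\le\delta\le1.
\end{equation}
The Heisenberg chain is the case $\lambda=1$, $D=\delta=0$.

A state $\omega$ on $\mathfrak A$ is a \emph{ground state} if
$\omega(A^*[H,A])\ge0$ for all $A\in\Aloc$. This implies $\omega([H,A])=0$.
We say that $\omega$ \emph{has gap} $\gamma>0$ if
\begin{equation}\label{gap}
 \omega(A^*[H,A])\ge\gamma\{\omega(A^*A)-|\omega(A)|^2\},\qquad A\in\Aloc.
\end{equation}

Let $H_L=\sum_{j=-L}^{L-1}h_j$ be the Hamiltonian of the ring with $2L$
sites, $L\ge2$, where $j$ is read modulo $2L$.
Write $E_L$ for its lowest eigenvalue, $K_L=H_L-E_L$, and $\omega_L$ for the
normalized trace over the kernel of $K_L$.
Convergence of states always means convergence on each local operator.

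\subsection{Uniqueness}
Our main result is as follows.

\begin{theorem}\label{T:main}
For every $S$ and all parameters in \eqref{range}, the Hamiltonian $H$ has
exactly one ground state $\omega$.
Moreover, any states $\rho_L$ on the rings with $\rho_L(K_L)\to0$ converge
to $\omega$ as $L\uparrow\infty$.
\end{theorem}

Several properties follow at once, since the state space is compact and the
ground-state condition passes to limits.
The state $\omega$ is pure and has every symmetry of $H$. For the
Heisenberg chain these include all translations, reflections, and spin
rotations.
Ground states of growing intervals converge to $\omega$ whatever terms are
added at the two ends.
Finally, $\omega(A)$ is a continuous function of $(\lambda,D,\delta)$ for
each $A$. In particular, there is no first-order transition in the region
\eqref{range}.

\subsection{An integer twist index}
In this subsection $\lambda=1$ and $D=0$, and $\omega^\delta$ denotes the
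unique ground state. For even $N\ge2$, put
\begin{equation}
 T_N=\exp\biggl[-\frac{2\pi i}{N}\sum_{j=1}^{N-1}jS^\z_j\biggr],
 \qquad n_j=S-(-1)^jS^\z_j .
\end{equation}
The operator $n_j$, with eigenvalues $0,1,\ldots,2S$, measures the deviation
from a N\'eel configuration.
For integer $S$ and a gapped $\omega^\delta$, the main theorem of
\cite{TasakiEquiv} states that $\omega^\delta(T_N)$ converges to the Ogata
index $\operatorname{Ind}(\omega^\delta)\in\{-1,1\}$.

We embed the twist expectation in the polynomial
\begin{equation}
 q_N(r)=\omega^\delta\bigl(T_N\,r^{\,n_1+\cdots+n_{N-1}}\bigr),
\end{equation}
which will be shown to have no zeros in $|r|<1$.
Its phase can thus be followed from $r=0$ to $r=1$, and we define
\begin{equation}\label{W}
 W_N(\delta)=S+\frac1\pi\lim_{r\uparrow1}\operatorname{Im}
 \int_0^r\frac{q_N'(s)}{q_N(s)}\,ds .
\end{equation}

\begin{theorem}\label{T:index}
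For every $S$ and $\delta$, the number $W_N(\delta)$ is well defined and has
the following properties.
\begin{enumerate}
\item[\rm(i)] $W_N(-\delta)=2S-W_N(\delta)$, and hence $W_N(0)=S$.
For integer $S$, one has $(-1)^S\omega^0(T_N)\ge0$ for every even $N$.
\item[\rm(ii)] If $\omega^\delta$ has gap $\gamma$, then $W_N(\delta)$ takes
one and the same integer value $W(\delta)$ for all even
$N>8\pi^2S^2/\gamma$, and $\omega^\delta(T_N)\to(-1)^{W(\delta)}$.
The function $W$ is constant on any interval of $\delta$ on which the states
have a common gap.
\item[\rm(iii)] $W(-1)=0$ and $W(1)=2S$.
\end{enumerate}
\end{theorem}

By (iii), $W$ counts the valence bonds crossing the cut between the sites
$-1$ and $0$ in the two dimer states. Part (i) needs no gap assumption.
Since $W$ cannot be constant on $[0,1]$ or on $[-1,0]$, we obtain the
following.

\begin{corollary}\label{C:transition}
For every $S$, the states $\omega^\delta$ have no common gap on
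$0\le\delta\le1$, nor on $-1\le\delta\le0$.
If the Heisenberg ground state $\omega^0$ is gapped, then $S$ is an integer
and $\operatorname{Ind}(\omega^0)=(-1)^S$.
\end{corollary}

For half-odd-integer $S$, this recovers the conclusion of
\cite{AffleckLieb}, whose uniqueness hypothesis is now verified.
For integer $S$, the evaluation of the index no longer requires the
hypothesis of \cite{Tasaki2025} on open chains.

\subsection{Application to the \texorpdfstring{$S=1$}{S=1} Heisenberg chain}
The main result of \cite{OpenAIPeriodic} is that, for the $S=1$ Heisenberg
chain, there is $\gamma_0>0$ such that $K_L$ has a one-dimensional kernel
and no eigenvalue in $(0,\gamma_0)$ for all large $L$.
The inequality \eqref{gap} for $\omega_L$ then passes to the limit.
This is our only use of a computer-assisted result.

\begin{corollary}\label{C:one}
The infinite $S=1$ antiferromagnetic Heisenberg chain has exactly one ground
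state. This state is gapped, and has $W=1$ and $\operatorname{Ind}=-1$.
\end{corollary}

Two results of \cite{Tasaki2025} are sharpened as well.
The existence of gapless edge excitations on the half-infinite chain was
derived there from the boundary-field gap, since proved in
\cite{OpenAIBoundary}, and from uniqueness. It is now unconditional.
The same paper shows that, as $D$ increases from $0$ to $\infty$, the
ground state must lose its gap, break inversion symmetry, or change
discontinuously. Theorem~\ref{T:main} leaves only the first possibility.

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}
We call a sequence of states $\rho_n$ on rings with $L_n\uparrow\infty$ a
\emph{cold sequence} if $\rho_n(K_{L_n})\to0$. A limit of a cold sequence is
a \emph{cold state}.
A local operator $A$ is \emph{rigid} if $\rho_n(A)-\rho_n'(A)\to0$ for any
two cold sequences on the same rings.
The rigid operators form a linear space that contains $1$ and is closed
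under adjoints.
We shall prove that every local operator is rigid, and then that every
ground state is cold.

\subsection{Absence of N\'eel order}
If a cold sequence $\rho_n$ converges to $\rho$, then
\begin{equation}\label{energy}
 \lim_{n\uparrow\infty}\rho_n(X^*K_{L_n}X)=\rho(X^*[H,X]),\qquad X\in\Aloc.
\end{equation}
To see this, write $K=K_{L_n}$ and $X^*KX=X^*[H,X]+X^*XK$ for large $n$.
For a local unitary $U$ we have $|\rho_n(UK)|^2\le\rho_n(UKU^*)\rho_n(K)\to0$,
because $\|UKU^*-K\|$ is bounded in $n$.
As $X^*X$ is a linear combination of local unitaries, \eqref{energy}
follows. In particular, cold states are ground states.

\begin{lemma}\label{L:Neel}
Every cold state $\rho$ satisfies $\rho(S^\x_j)=\rho(S^\y_j)=0$.
Consequently, $S^\x_j$ and $S^\y_j$ are rigid.
\end{lemma}

\begin{proof}
For a finitely supported real sequence $f$, put
\[
 Q(f)=\sum_jf_jS^\z_j,\qquad \|f\|^2=\sum_jf_j^2,\qquad
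 \calD(f)=\sum_j(f_{j+1}-f_j)^2 .
\]
Gaussian domination (Appendix~\ref{S:GD}) states that
\begin{equation}\label{GD}
 K_L+\lambda\sum_jJ_j\bigl\{\varphi_j(S^\z_j+S^\z_{j+1})
 +\tfrac12\varphi_j^2\bigr\}\ge0
\end{equation}
for all real $\varphi_j$.
Choose a parity of $j$ for which $J_j\ge1$, and call the corresponding bonds
$(j,j+1)$ strong. Suppose that $f_j=f_{j+1}$ on each strong bond.
With $\varphi_j=tf_j/(\lambda J_j)$ on strong bonds and $\varphi_j=0$ on
the others, \eqref{GD} gives
$K_L+tQ(f)+t^2\|f\|^2/(4\lambda)\ge0$.

Multiply on both sides by $1+sQ(g)$, take the expectation in $\rho_n$, and
use \eqref{energy}. The limit is a nonnegative polynomial in
$(s,t)\in\bbR^2$ that vanishes at the origin. Its quadratic part
\[
 s^2\rho\bigl(Q(g)[H,Q(g)]\bigr)+2st\,\rho\bigl(Q(f)Q(g)\bigr)
 +t^2\frac{\|f\|^2}{4\lambda}
\]
is therefore nonnegative. By stationarity, the first coefficient is
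\[
 \frac12\rho\bigl([Q(g),[H,Q(g)]]\bigr)
 =-\frac12\sum_jJ_j(g_{j+1}-g_j)^2\rho(S^\x_jS^\x_{j+1}+S^\y_jS^\y_{j+1})
 \le2S^2\calD(g).
\]
We conclude that
\begin{equation}\label{QQ}
 \bigl|\rho\bigl(Q(f)Q(g)\bigr)\bigr|^2\le\frac{S^2}{2\lambda}\|f\|^2\,\calD(g).
\end{equation}

Fix a site $j$, and number the strong bonds by $m\in\bbZ$ so that bond $0$
contains $j$. Let $f^{(k)}$ equal $\max\{0,1-4^{-k}|m|\}$ on bond $m$.
Then $\|f^{(k)}\|^2\le4^{k+1}$ and $\calD(f^{(k)})=2\cdot4^{-k}$, so
\eqref{QQ} yields
\[
 \bigl|\rho\bigl(Q(f^{(k)})Q(f^{(l)})\bigr)\bigr|
 \le2S\lambda^{-1/2}\,2^{-|k-l|}.
\]
The average $Q=\nu^{-1}\sum_{k=1}^\nu Q(f^{(k)})$ thus satisfies
$\rho(Q^2)\le6S\lambda^{-1/2}/\nu$.
Since $[Q,S^\y_j]=-iS^\x_j$ and $[Q,S^\x_j]=iS^\y_j$, both $|\rho(S^\x_j)|$
and $|\rho(S^\y_j)|$ are at most $2S\rho(Q^2)^{1/2}$.
Now let $\nu\uparrow\infty$.
Rigidity follows because every subsequence of a cold sequence has a
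convergent subsequence.
\end{proof}

\subsection{Rigidity from the Lee--Yang theorem}
Introduce the staggered spins
$\boldsymbol R_j=((-1)^jS^\x_j,(-1)^jS^\y_j,S^\z_j)$, and put
$G_j(\boldsymbol b)=1+\boldsymbol b\cdot\boldsymbol R_j/S$ for
$\boldsymbol b\in\bbC^3$. We call $\boldsymbol b$ \emph{admissible} if
\begin{equation}\label{adm}
 |1+b^\x|\ge|1-b^\x|+2|b^\y|+2|b^\z| .
\end{equation}
This condition is invariant under complex conjugation.
The next lemma is a form of the theorem of Asano \cite{Asano} and of Suzuki
and Fisher \cite{SuzukiFisher}. It is proved in Appendix~\ref{S:LY}.

\begin{lemma}\label{L:LY}
Let $A(u)$ be an operator on a ring, depending analytically on $u$ in a
connected open subset of $\bbC^d$.
Suppose that each $A(u)$ is nonzero and is a finite product of factors
$e^{-tK_L}$ with $t\ge0$, $G_j(\boldsymbol b)$ with $\boldsymbol b$
admissible, and $z^{S-R^\x_j}$ with $|z|\le1$.
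Then $\Tr A(u)$ vanishes either identically or nowhere.
\end{lemma}

The following lemma is the central step of the proof. Let
\[
 \calU_1=\{y\in\bbC:|y|<\tfrac12\},\qquad
 \calU_k=\{y\in\bbC:0<|y|<\tfrac12,\ |\arg y|<\tfrac\pi3\}\quad(k\ge2).
\]

\begin{lemma}\label{L:kink}
Let $G(y)$ be a fixed finite product of operators $G_j(\boldsymbol b)$, with
each $\boldsymbol b$ an affine function of $y$.
Assume that, for $y\in\calU_k$, each $\boldsymbol b$ is admissible and
$G(y)$ is invertible. Assume further that
\begin{equation}
 G(y)=B(y)+y^kV,\qquad V=V^*,
\end{equation}
where $B$ is a polynomial with rigid coefficients and $\rho(B(0))=1$ for
every cold state $\rho$. Then $V$ is rigid.
\end{lemma}

\begin{proof}
Suppose not. Then there are cold sequences $\rho_n,\rho_n'$ on the same
rings with $|\rho_n(V)-\rho_n'(V)|$ bounded away from zero.
We may assume that $\rho_n$ converges to a state $\rho$.
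Put $f(y)=\rho(B(y))$, so that $f(0)=1$.

Let $P_{n,\varepsilon}$ be the spectral projection of $K_{L_n}$ onto
$[0,\varepsilon]$.
After passing to a subsequence, the largest and the smallest eigenvalue of
the compression of $V$ to the range of $P_{n,\varepsilon}$ converge as
$n\uparrow\infty$, for each rational $\varepsilon>0$.
These limits are monotone in $\varepsilon$, and tend to numbers $v_+$ and
$v_-$ as $\varepsilon\downarrow0$.
Since $\rho_n(P_{n,\varepsilon})$ and $\rho_n'(P_{n,\varepsilon})$ tend to
one, all limit points of $\rho_n(V)$ and $\rho_n'(V)$ lie in $[v_-,v_+]$.
Hence $v_+>v_-$.

For any rigid $A$,
\begin{equation}\label{scalar}
 \lim_{\varepsilon\downarrow0}\limsup_{n\uparrow\infty}
 \bigl\|P_{n,\varepsilon}(A-\rho(A))P_{n,\varepsilon}\bigr\|=0 .
\end{equation}
It suffices to check this for self-adjoint $A$. If it failed, we could choose
$n_i\uparrow\infty$, $\varepsilon_i\downarrow0$, and unit vectors in the
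ranges of $P_{n_i,\varepsilon_i}$ in which the expectation of $A$ stays away
from $\rho(A)$. These vectors define a cold sequence, contrary to rigidity.
It follows from \eqref{scalar} that both the upper and the lower limit in
$n$ of $\|P_{n,\varepsilon}G(y)P_{n,\varepsilon}\|$ converge, as
$\varepsilon\downarrow0$, to
\begin{equation}
 F(y)=\max\{F_+(y),F_-(y)\},\qquad F_\pm(y)=|f(y)+y^kv_\pm| .
\end{equation}

We now replace the projections by operators to which Lemma~\ref{L:LY}
applies. The operator $M_{n,t}(y)=e^{-tK_{L_n}}G(y)e^{-tK_{L_n}}$ satisfies
\[
 e^{-2t\varepsilon}\|P_{n,\varepsilon}G(y)P_{n,\varepsilon}\|
 \le\|M_{n,t}(y)\|
 \le\|P_{n,\varepsilon}G(y)P_{n,\varepsilon}\|+2e^{-t\varepsilon}\|G(y)\| .
\]
Therefore
\begin{equation}\label{Mlimit}
 \liminf_{n\uparrow\infty}\|M_{n,t}(y)\|\ge F(y)\ \text{ for all }t,\qquad
 \limsup_{t\uparrow\infty}\limsup_{n\uparrow\infty}\|M_{n,t}(y)\|\le F(y).
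\end{equation}
For a positive integer $m$, consider
\begin{equation}
 Z(y,y')=\Tr\bigl[\bigl(M_{n,t}(y)\,M_{n,t}(\overline{y'})^*\bigr)^m\bigr].
\end{equation}
This function is analytic on the convex set $\calU_k\times\calU_k$ and
positive on the connected subset $y'=\bar y$.
By Lemma~\ref{L:LY} it has no zeros.
It thus has an analytic $m$th root that is positive on $y'=\bar y$.
The root is bounded by $(2S+1)^{2L_n/m}\sup_{\calU_k}\|G\|^2$, and its value
at $(y,\bar y)$ tends to $\|M_{n,t}(y)\|^2$ as $m\uparrow\infty$.
Using Montel's theorem, take subsequential limits first in $m$, then in $n$,
and then in $t$.
By \eqref{Mlimit}, the result is an analytic function $g$ on
$\calU_k\times\calU_k$ with $g(y,\bar y)=F(y)^2$.
So $F^2$ is real analytic on $\calU_k$.

On the other hand,
\[
 F_+(y)^2-F_-(y)^2=(v_+-v_-)\bigl\{2\operatorname{Re}(\overline{f(y)}\,y^k)
 +(v_++v_-)|y|^{2k}\bigr\}.
\]
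This is positive for small $y>0$ and negative for small $y$ with
$\arg y=3\pi/(5k)$. Both rays start in $\calU_k$.
Hence $F^2$ agrees with $F_+^2$ on one nonempty open set and with $F_-^2$ on
another. By real analyticity $F_+^2=F^2=F_-^2$ on all of $\calU_k$, which is
a contradiction.
\end{proof}

\begin{proposition}\label{P:rigid}
Every local operator is rigid, and every cold state is pure.
\end{proposition}

\begin{proof}
Let $\mathcal P_k$ be the span of the products of at most $k$ spin
components. The union of these spaces is $\Aloc$.
We show by induction that $\mathcal P_k$ consists of rigid operators.

Lemma~\ref{L:Neel} covers $R^\x_j$ and $R^\y_j$. It also shows that
$G(y)=G_j((\frac12,0,y))$ satisfies the hypotheses of Lemma~\ref{L:kink}
with $k=1$ and $V=R^\z_j/S$. This settles $\mathcal P_1$.

Let $k\ge2$. Modulo $\mathcal P_{k-1}$, the space $\mathcal P_k$ is spanned
by the products $A_1\cdots A_k$, where
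$A_i=\boldsymbol u_i\cdot\boldsymbol R_{j_i}/S$ and each $\boldsymbol u_i$ is
one of $(1,0,0)$, $(1,\frac14,0)$, $(1,0,\frac14)$. The sites need not be
distinct. Put
\[
 G(y)=(1+yA_1)\cdots(1+yA_k),\qquad V=\tfrac12(A_1\cdots A_k+A_k\cdots A_1).
\]
For $y\in\calU_k$ we have $\|yA_i\|<1$ and
\[
 |1+y|-|1-y|=\frac{4\operatorname{Re}y}{|1+y|+|1-y|}\ge\frac23|y| ,
\]
so $G(y)$ is invertible and each $y\boldsymbol u_i$ is admissible.
The spin commutation relations give $A_1\cdots A_k-V\in\mathcal P_{k-1}$.
The polynomial $B(y)=G(y)-y^kV$ therefore has coefficients in
$\mathcal P_{k-1}$, and $B(0)=1$.
By Lemma~\ref{L:kink}, $V$ is rigid, and so is $A_1\cdots A_k$.

For purity, let a cold sequence $\rho_n$ converge to $\rho$, and let
$(\mathcal H,\pi,\Omega)$ be the GNS triple of $\rho$.
We use the standard facts that $\pi(X)\Omega\mapsto\pi([H,X])\Omega$ has a
nonnegative self-adjoint closure $H_\rho$, and that the spectral projections
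of $H_\rho$ lie in $\pi(\mathfrak A)''$
\cite[Proposition~5.3.19 and Theorem~6.2.4]{BR}.
Given a unit vector $\xi\in\ker H_\rho$, choose $X_m\in\Aloc$ with
$\pi(X_m)\Omega\to\xi$ and $\rho(X_m^*[H,X_m])\to0$.
If $n(m)$ grows fast enough, \eqref{energy} shows that the states
\[
 A\mapsto\rho_{n(m)}(X_m^*AX_m)/\rho_{n(m)}(X_m^*X_m)
\]
form a cold sequence converging to $\langle\xi,\pi(\cdot)\xi\rangle$.
By rigidity this limit is $\rho$.
Polarization gives $\langle\xi,\pi(A)\Omega\rangle=\rho(A)\langle\xi,\Omega\rangle$
for all $\xi\in\ker H_\rho$. Since $\Omega$ is cyclic,
$\ker H_\rho=\bbC\Omega$.
Every element of the commutant $\pi(\mathfrak A)'$ thus maps $\Omega$ to a
multiple of itself, and is a scalar. Hence $\rho$ is pure.
\end{proof}

\subsection{Gluing at small energy cost}
Group the sites $2x,2x+1$ into the \emph{cell} $x$.
Then $H=\sum_x\tilde h_x$, where $\tilde h_x=h_{2x}+h_{2x+1}$ acts on the
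cells $x,x+1$. Put $\kappa=\|\tilde h_x\|$.
A state is \emph{periodic} if it is invariant under translation by one cell.

A quantum channel acting on finitely many cells cannot lower the energy of a
ground state $\sigma$. Indeed, if its Kraus operators are $X_i$, the change
in energy is $\sum_i\sigma(X_i^*[H,X_i])\ge0$.
Let $\tilde K_m$ be $\sum_{x=1}^{m-1}\tilde h_x$ minus its lowest
eigenvalue, and let $\chi$ be a unit vector in its kernel.
Resetting the cells $1,\ldots,m$ to $\chi$ shows that
\begin{equation}\label{excess}
 0\le\sigma(\tilde K_m)\le4\kappa .
\end{equation}
It follows that every periodic ground state has the same energy per cell,
$\sigma(\tilde h_x)=e_0:=\lim_LE_L/L$.

For $m>2\ell$, we divide the \emph{window} of cells $[0,m+1]$ into five
consecutive blocks,
\[
 \blk A=\{0\},\quad \blk B=[1,\ell],\quad \blk C=[\ell+1,m-\ell],\quad
 \blk{B'}=[m-\ell+1,m],\quad \blk{A'}=\{m+1\}.
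\]
Subscripts on states denote reduced density matrices.

\begin{lemma}\label{L:glue}
Let $\sigma$ be a periodic ground state and $\varepsilon>0$.
There exist $\ell$ and $\eta>0$ with the following property.
For every $m>2\ell$ there is a channel $\Phi$ from $\blk{BB'}$ to
$\blk{BCB'}$ such that every density matrix $\mu$ on $\blk{ABB'A'}$ with
$\|\mu-\sigma_{\blk{ABB'A'}}\|_1\le\eta$ satisfies
\begin{equation}\label{glue}
 (\Phi\mu)\biggl(\sum_{x=0}^m\tilde h_x\biggr)\le(m+1)e_0+\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\Lambda$ with $6\kappa\sqrt{4\kappa/\Lambda}\le\varepsilon/2$, and
then $\eta$ with $2\eta(\Lambda+2\kappa)\le\varepsilon/2$.

Let $s_n$ be the entropy of $n$ consecutive cells in $\sigma$.
By strong subadditivity, the bounded sequence $d_n=s_{n+1}-s_n$ decreases to
a limit $d_\infty$. The chain rule for conditional mutual information gives
\begin{align*}
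 I(\blk{AA'}:\blk C|\blk{BB'})
 &=I(\blk A:\blk C|\blk{BB'})+I(\blk{A'}:\blk C|\blk{ABB'})\\
 &\le I(\blk A:\blk{CB'}|\blk B)+I(\blk{A'}:\blk{ABC}|\blk{B'})\\
 &=(d_\ell-d_m)+(d_\ell-d_{m+1})\le2(d_\ell-d_\infty).
\end{align*}
The theorem of Fawzi and Renner \cite{FawziRenner} states that, for any
finite-dimensional tripartite state $\sigma_{\blk{XYZ}}$, there is a channel
$\mathcal R$ from $\blk Y$ to $\blk{YZ}$ with
$\|\mathcal R\sigma_{\blk{XY}}-\sigma_{\blk{XYZ}}\|_1\le2\sqrt{I(\blk X:\blk Z|\blk Y)}$,
where natural logarithms are used.
If $\ell$ is large enough, we therefore have, for every $m>2\ell$, a channel
$\mathcal R$ from $\blk{BB'}$ to $\blk{BCB'}$ with
$\|\mathcal R\sigma_{\blk{ABB'A'}}-\sigma_{[0,m+1]}\|_1\le\eta$.
Then $\|\mathcal R\mu-\sigma_{[0,m+1]}\|_1\le2\eta$.

This alone would allow an energy error of order $\eta m$, so we add a second
step. Let $P$ be the spectral projection of $\tilde K_m$ onto $[0,\Lambda]$.
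Let $\mathcal T$ be the channel that measures $P$ and, if the outcome is
zero, resets the cells $1,\ldots,m$ to $\chi$.
With $\partial=\tilde h_0+\tilde h_m$, its adjoint maps
$\tilde K_m+\partial$ to
\[
 Y=P(\tilde K_m+\partial)P+(1-P)\otimes\langle\chi|\partial|\chi\rangle,
 \qquad\|Y\|\le\Lambda+2\kappa,
\]
where $\langle\chi|\partial|\chi\rangle$ acts on $\blk{AA'}$.
By \eqref{excess}, $q=\sigma(1-P)$ is at most $4\kappa/\Lambda$.
The Cauchy--Schwarz inequality gives
$|\sigma(P\partial P)-\sigma(\partial)|\le4\kappa\sqrt q$, and hence
$\sigma(Y)\le\sigma(\tilde K_m+\partial)+6\kappa\sqrt q$.
For $\Phi=\mathcal T\mathcal R$ we obtain
\[
 (\Phi\mu)(\tilde K_m+\partial)=(\mathcal R\mu)(Y)
 \le\sigma(Y)+2\eta\|Y\|\le\sigma(\tilde K_m+\partial)+\varepsilon,
\]
which is \eqref{glue}.
\end{proof}

The channel $\Phi$ does not act on $\blk A$ or $\blk{A'}$, so it changes no
energy term other than those in \eqref{glue}.
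Note also that pure states have the cluster property
\cite[Theorem~2.6.10]{BR}. If $\sigma$ is pure, we can therefore choose $m$,
after $\ell$ and $\eta$, so that
\begin{equation}\label{cluster}
 \|\sigma_{\blk{AB}}\otimes\sigma_{\blk{B'A'}}-\sigma_{\blk{ABB'A'}}\|_1\le\eta/2 .
\end{equation}
Then $\Phi$ can join two independent pieces of chain, provided that their
ends are close to $\sigma$.

\subsection{Every ground state is cold}
We complete the proof in three steps, each of which uses
Lemma~\ref{L:glue}.

\medskip\noindent{\em Step 1: The energy of a ring.}\/ We claim that
\begin{equation}\label{Casimir}
 \liminf_{L\uparrow\infty}\,(E_L-Le_0)\ge0 .
\end{equation}
Otherwise there is $\varepsilon>0$ with $E_L\le Le_0-2\varepsilon$ along a
sequence of lengths $L$. We may assume that $\omega_L$ converges along it to
a state $\sigma$. This state is periodic and cold, and hence pure.
Apply Lemma~\ref{L:glue} to $\sigma$ and fix $m$ as in \eqref{cluster}.

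Take $r\ge2$ independent copies of the ring in the state $\omega_L$, and
discard the block $\blk C$ from each. Each copy becomes an open segment that
begins with $\blk{B'A'}$ and ends with $\blk{AB}$.
Apply $\Phi$ to the block $\blk B$ of each copy together with the block
$\blk{B'}$ of the next one, cyclically.
The result is a state on the ring with $rL$ cells.
For large $L$ the hypothesis of the lemma holds at every junction. Since
$\omega_L(\tilde h_x)=E_L/L$, we get
\[
 E_{rL}/r\le E_L+(m+1)(e_0-E_L/L)+\varepsilon .
\]
The left-hand side tends to $Le_0$ as $r\uparrow\infty$. For large $L$ this
contradicts $E_L\le Le_0-2\varepsilon$.

\medskip\noindent{\em Step 2: Periodic ground states.}\/ Let $\sigma$ be any
periodic ground state. Given $\varepsilon>0$, take $\ell$ and $\eta$ from
Lemma~\ref{L:glue}. We do not yet know that $\sigma$ has the cluster
property, and use recurrence instead.

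For $|s|>\ell$, let $\mu_s$ be the density matrix of $\sigma$ on the ordered
pair of blocks $[0,\ell]$ and $[s,s+\ell]$.
Its entries are finitely many functions $\langle\xi,U^s\xi'\rangle$, where
$U$ is the unitary that implements the cell translation in the GNS
representation of $\sigma$.
Split each $\xi'$ into its components $\xi'_{\rm p}$ and $\xi'_{\rm c}$ in
the pure point and continuous subspaces of $U$.
By almost periodicity, the set of $s$ for which all
$\|U^s\xi'_{\rm p}-\xi'_{\rm p}\|$ are below a given positive number has
bounded gaps.
By Wiener's theorem, $\langle\xi,U^s\xi'_{\rm c}\rangle\to0$ as
$s\to\pm\infty$ outside a set of density zero.
There is thus a set $\Sigma\subset\bbZ$, unbounded above and below, such
that $\|\mu_s-\mu_{s'}\|_1\le\eta$ for all $s,s'\in\Sigma$.

Choose $m>2\ell$ with $s=m-\ell+1\in\Sigma$, and then
$L\ge4m+1/\varepsilon$ with $s-L\in\Sigma$.
Restrict $\sigma$ to the cells $[s,L+\ell]$ and read the labels modulo $L$.
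This gives a state on the ring with the block $\blk C$ missing. Its density
matrix on $\blk{ABB'A'}$ is $\mu_{s-L}$, while $\sigma_{\blk{ABB'A'}}=\mu_s$.
Applying $\Phi$, we obtain a state on the ring that has energy at most
$Le_0+\varepsilon$ and agrees with $\sigma$ on the cells $[m+1,L]$.
Rotate it by $\lfloor L/2\rfloor$ cells, and let $\varepsilon\downarrow0$.
By \eqref{Casimir}, these states form a cold sequence converging to
$\sigma$.

Every periodic ground state is therefore pure by Proposition~\ref{P:rigid}.
The periodic ground states form a convex set, which contains all limit
points of $\omega_L$. So this set consists of a single pure state $\omega$,
and $\omega_L\to\omega$.
By rigidity, every cold sequence converges to $\omega$.

\medskip\noindent{\em Step 3: Arbitrary ground states.}\/ Let $\omega'$ be
any ground state, and let $\omega'_x$ be its translate that brings the cell
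$x$ to the origin.
Consider a weak limit point, as $n\uparrow\infty$, of the distribution of
$\omega'_x$ with $x$ uniform in $[n,2n]$.
It is a probability measure on the state space whose barycenter is a
periodic ground state, namely $\omega$. Since $\omega$ is pure, the measure
is the point mass at $\omega$.
Thus $\omega$ is a limit point of $\omega'_x$ as $x\to+\infty$, and likewise
as $x\to-\infty$.

Given $\varepsilon>0$, apply Lemma~\ref{L:glue} to $\omega$ and fix $m$ as
in \eqref{cluster}.
Choose $x_-<0<x_+$ with $|x_\pm|>m+1+1/\varepsilon$ such that $\omega'$ is
close to $\omega$ on both windows $[x_\pm,x_\pm+m+1]$.
Then choose $L$ so large that the ring contains $[x_-,x_++m+1]$ as a proper
subinterval and $\omega_L$ is also close to $\omega$ on both windows.
Here ``close'' means that, in each window, the following two conditions
hold.
\begin{enumerate}
\item[(a)] The products
$\omega'_{\blk{AB}}\otimes(\omega_L)_{\blk{B'A'}}$ and
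$(\omega_L)_{\blk{AB}}\otimes\omega'_{\blk{B'A'}}$ are within $\eta$ of
$\omega_{\blk{ABB'A'}}$.
\item[(b)] The sum of the $m+1$ energy terms has expectation at least
$(m+1)e_0-\varepsilon$ in both $\omega'$ and $\omega_L$.
\end{enumerate}

Prepare the infinite chain and the ring in the state
$\omega'\otimes\omega_L$, and exchange the cells $[x_-+\ell+1,x_++\ell]$
between the two systems.
In each of the four windows, discard $\blk C$ and apply $\Phi$.
By (a), (b), and \eqref{glue}, the energy in each window increases by at
most $2\varepsilon$.
Every other energy term either keeps its expectation or exchanges it with
the same term of the other system.
So the total energy increases by at most $8\varepsilon$.

Seen from the infinite chain, the whole operation is a channel on finitely
many cells, and cannot lower the energy of $\omega'$.
The final state $\rho$ of the ring therefore satisfies
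$\rho(K_L)\le8\varepsilon$.
It agrees with $\omega'$ on the cells $[x_-+m+1,x_+]$.
Letting $\varepsilon\downarrow0$, we see that $\omega'$ is cold.
By Step~2, $\omega'=\omega$. This proves Theorem~\ref{T:main}.
\hfill\rule{1.5mm}{3mm}

\section{Proof of Theorem~\ref{T:index}}\label{S:index}
Write $\omega=\omega^\delta$, and consider the polynomial
\[
 p_N(z_1,\ldots,z_{N-1})=\omega\biggl(\prod_{j=1}^{N-1}z_j^{n_j}\biggr).
\]
Its coefficients are nonnegative and sum to one.
By rotation invariance, we may replace $n_j$ by $S-R^\x_j$. Then
\[
 p_N(z)=\lim_{L\uparrow\infty}\lim_{t\uparrow\infty}
 \frac{\Tr\bigl[e^{-tK_L}\prod_jz_j^{S-R^\x_j}\bigr]}{\Tr e^{-tK_L}} ,
\]
and Lemma~\ref{L:LY} and Hurwitz's theorem show that $p_N$ has no zeros in
the open unit polydisc.
Let $\log p_N$ be the branch that is real at the origin. It extends
continuously to the points of the closed polydisc where $p_N\ne0$, and is
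real on $[0,1]^{N-1}$.

For real $\alpha_1,\ldots,\alpha_{N-1}$, put
$U(\alpha)=\exp[-i\sum_{j=1}^{N-1}\alpha_jS^\z_j]$ and
$z_j(\alpha)=e^{i(-1)^j\alpha_j}$. Since $S^\z_j=(-1)^j(S-n_j)$,
\[
 \omega(U(\alpha))=e^{-iS\sum_j(-1)^j\alpha_j}\,p_N(z(\alpha)).
\]
Whenever this is nonzero, it has the phase $\pi w_N(\alpha)$, where
\begin{equation}\label{w}
 w_N(\alpha)=\frac1\pi\biggl\{-S\sum_{j=1}^{N-1}(-1)^j\alpha_j
 +\operatorname{Im}\log p_N(z(\alpha))\biggr\}.
\end{equation}
The $\pi$ rotation about the $\x$ axis maps $U(\alpha)$ to its adjoint, so
$\omega(U(\alpha))$ is real.
Thus $w_N$ is a continuous integer-valued function on the set where
$\omega(U(\alpha))\ne0$.

The profile $\alpha^N_j=2\pi j/N$ gives $U(\alpha^N)=T_N$ and
$\sum_{j=1}^{N-1}(-1)^j\alpha^N_j=-\pi$. Hence
\begin{equation}\label{qp}
 q_N(r)=e^{i\pi S}p_N(r\,z(\alpha^N)).
\end{equation}
This polynomial has no zeros in $|r|<1$, and its phase has a limit as
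$r\uparrow1$. So $W_N$ is well defined, and $W_N=w_N(\alpha^N)$ if
$\omega(T_N)\ne0$.

\medskip\noindent{\em Part} (i).
The reflection $j\mapsto N-j$ exchanges even and odd bonds.
By Theorem~\ref{T:main}, it maps $\omega^\delta$ to $\omega^{-\delta}$.
It maps $n_j$ to $n_{N-j}$, and $z_{N-j}(\alpha^N)=\overline{z_j(\alpha^N)}$.
Changing the sign of $\delta$ therefore replaces $p_N(rz(\alpha^N))$ by its
complex conjugate, for real $r$. This gives $W_N(-\delta)-S=S-W_N(\delta)$.
At $\delta=0$ the function is real, positive at $r=0$, and nonzero on
$[0,1)$. Its value $e^{-i\pi S}\omega^0(T_N)$ at $r=1$ is thus nonnegative.

\medskip\noindent{\em Part} (ii).
We use the twist-energy estimate and the deformation argument of
\cite{AffleckLieb,Tasaki2018}.
Extend each profile by $\alpha_j=0$ to the left and $\alpha_j=2\pi$ to the
right. For $U=U(\alpha)$,
\[
 U^*[H,U]+U[H,U^*]=2\sum_jJ_j\{\cos(\alpha_{j+1}-\alpha_j)-1\}
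 (S^\x_jS^\x_{j+1}+S^\y_jS^\y_{j+1}),
\]
which has norm at most $4S^2\calD(\alpha)$.
Applying \eqref{gap} to $U$ and $U^*$ gives
\begin{equation}\label{twistbound}
 \gamma\{1-\omega(U(\alpha))^2\}\le2S^2\calD(\alpha).
\end{equation}
By convexity, $\calD\le4\pi^2/N$ on the line segment from $\alpha^N$ to
$\alpha^{N+2}$. If $N>8\pi^2S^2/\gamma$, the expectation does not vanish on
this segment, and so $w_{N+2}(\alpha^{N+2})=w_{N+2}(\alpha^N)$.
The latter equals $w_N(\alpha^N)$. Indeed, the two additional angles $2\pi$
cancel in the alternating sum in \eqref{w}, and $p_{N+2}(z,1,1)=p_N(z)$. The
two logarithms agree because both are real for $z\in[0,1]^{N-1}$.
Thus $W_N$ is an integer $W$ independent of $N$, and \eqref{twistbound}
gives $\omega(T_N)\to(-1)^W$.

On an interval of $\delta$ with a common gap, fix one such $N$.
The coefficients of $q_N$ are continuous in $\delta$ by
Theorem~\ref{T:main}, and $q_N$ has no zeros on $[0,1]$.
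So the integer \eqref{W} is continuous in $\delta$, and hence constant.

\medskip\noindent{\em Part} (iii).
At $\delta=-1$ the ground state is the product of singlets on the bonds
$(2x,2x+1)$, and it is gapped. For $0\le t\le1$ and $N>4S$,
\[
 \omega(U(t\alpha^N))=\biggl(\frac1{2S+1}\sum_{m=-S}^S
 \cos\frac{2\pi tm}{N}\biggr)^{N/2}>0 .
\]
Therefore $W(-1)=w_N(\alpha^N)=w_N(0)=0$, and (i) gives $W(1)=2S$.
\hfill\rule{1.5mm}{3mm}

\section{Discussion}
We have proved the uniqueness part of Haldane's picture for all spins.
For half-odd-integer $S$ the unique ground state is gapless, and for $S=1$
it is gapped by \cite{OpenAIPeriodic}.
What remains is the gap for integer $S\ge2$. Our compactness arguments give
no rate of decay of correlations, and do not settle this question.
Theorem~\ref{T:index} fixes the sign of the twist expectation, but does not
keep it away from zero.

For the same reason, Corollary~\ref{C:transition} does not produce $2S$
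\emph{distinct} transition points. The total change of $W$ is $2S$, but we
have not shown that it changes in unit steps.
We also do not claim that $W$ is invariant along arbitrary symmetric gapped
paths. Its definition relies on the absence of Lee--Yang zeros, which may
fail for frustrated interactions. This is how it can coexist with the
$\bbZ_2$ classification of symmetry-protected phases.

The three parts of the uniqueness proof have different scopes.
Reflection positivity enters only in Lemma~\ref{L:Neel}, and the proof of
Lemma~\ref{L:kink} makes no use of the dimension.
The gluing argument applies to any periodic finite-range chain for which
Proposition~\ref{P:rigid} holds.
Another proof of Lemma~\ref{L:Neel} would thus extend Theorem~\ref{T:main}
to $-1<\lambda\le0$, where Lemma~\ref{L:LY} is still valid.

\appendix
\section{Proof of Lemma~\ref{L:LY}}\label{S:LY}
We follow the contraction method of \cite{Asano,SuzukiFisher}.
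On $\bbC^2$, choose a basis $|0\rangle,|1\rangle$ in which
$(\sigma^\x,\sigma^\y,\sigma^\z)$ are the standard Pauli matrices
$(\tau^3,\tau^1,\tau^2)$.
To a matrix $A$ on $(\bbC^2)^{\otimes\nu}$ associate the polynomial
\[
 P_A(z,w)=\sum_{s,s'\in\{0,1\}^\nu}A_{ss'}\prod_iz_i^{s_i}w_i^{s_i'} .
\]
Let $\calL$ consist of the zero matrices and of all $A$ for which $P_A$ has
no zeros in the open unit polydisc.
This class is closed under scalar multiples, tensor products, and, by
Hurwitz's theorem, limits.
It contains every $2\times2$ matrix with
$|A_{00}|\ge|A_{01}|+|A_{10}|+|A_{11}|$.

Suppose that $a+bz+cw+dzw\ne0$ for $|z|,|w|<1$. Setting $z=w$ and
considering the product of the roots shows that $a\ne0$ and $|d|\le|a|$.
Hence the \emph{contraction} $a+d\zeta$ is nonzero for $|\zeta|<1$.
For nonzero $A,B\in\calL$, contract each $w_i$ of $P_A$ with the variable
$z_i$ of $P_B$, and let all $\zeta_i\uparrow1$. This shows that
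$AB\in\calL$.
Contracting $z_i$ with $w_i$ in $P_A$ itself shows that
\begin{equation}\label{trace}
 \sum_sA_{ss}\,r^{s_1+\cdots+s_\nu}\ne0\qquad
 (0\le r<1,\ A\in\calL,\ A\ne0).
\end{equation}

We next show that $e^{tX}\in\calL$ for $t\ge0$ and
\begin{equation}\label{X}
 X=\sigma^\x\otimes\sigma^\x+a\,\sigma^\y\otimes\sigma^\y
 +a'\sigma^\z\otimes\sigma^\z,\qquad a,a'\in[-1,1].
\end{equation}
By the Lie product formula it suffices to treat $a,a'=\pm1$, and by
conjugation with $\sigma^\x\otimes1\in\calL$ we may take $a=1$.
For $a'=1$, the matrix $(X+1)/2$ is the swap. The polynomial of $e^{tX}$ is
then proportional to
\[
 (1+z_1w_1)(1+z_2w_2)+c\,(1+z_1w_2)(1+z_2w_1)
\]
with $c\ge0$.
Dividing by $(1+z_2w_1)(1+z_2w_2)$ gives $\phi(w_1)+c\,\phi(w_2)$, where
$\phi(w)=(1+z_1w)/(1+z_2w)$.
The image of the unit disc under $\phi$ is a disc or a point, and does not
contain zero. By convexity the sum is nonzero.
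For $a'=-1$ we have $(X+1)/2=(|00\rangle+|11\rangle)(\langle00|+\langle11|)$,
and the polynomial has the same form with $z_2$ and $w_2$ interchanged.

Now represent $\boldsymbol R_j$ as
$\frac12\sum_{a=1}^{2S}\boldsymbol\sigma_{j,a}$ on the symmetric subspace of
$2S$ qubits. The projection $\Pi$ onto the product of these subspaces
belongs to $\calL$, being the limit as $t\uparrow\infty$ of
$\exp[t\sum_j\sum_{a<a'}(\boldsymbol\sigma_{j,a}\cdot\boldsymbol\sigma_{j,a'}-1)]$.
Up to an additive constant,
\[
 -K_L=\sum_jJ_j(R^\x_jR^\x_{j+1}+R^\y_jR^\y_{j+1}-\lambda R^\z_jR^\z_{j+1})
 +D\sum_j\{(R^\x_j)^2+(R^\y_j)^2\}.
\]
In terms of the qubits, the right-hand side commutes with $\Pi$, and is a
constant plus a nonnegative combination of operators \eqref{X}.
So $e^{-tK_L}$, extended by zero outside the range of $\Pi$, lies in $\calL$.
The same holds for $G_j(\boldsymbol b)$, whose extension is
$\Pi(1+\boldsymbol b\cdot\boldsymbol\sigma_{j,1})\Pi$, because \eqref{adm}
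implies the criterion for $2\times2$ matrices above.
It also holds for $z^{S-R^\x_j}$, whose extension is
$\Pi\bigotimes_a\operatorname{diag}(1,z)_{j,a}$.
The extension of each $A(u)$ is therefore a nonzero element of $\calL$.
The lemma follows from \eqref{trace} and Hurwitz's theorem in $u$, as
$r\uparrow1$.\hfill\rule{1.5mm}{3mm}

\section{Proof of the inequality (\ref{GD})}\label{S:GD}
This is the argument of \cite{DLS,KLS}, with alternation and anisotropy
included.
Rotate the spins on odd sites by $\pi$ about the $\y$ axis, and put
$\psi_j=(-1)^j\varphi_j$. Since $J_{j-1}+J_j=2$, the left-hand side of
\eqref{GD} becomes $H(\psi)-E_L$, where
\[
 H(\psi)=\sum_jJ_j\Bigl\{-S^\x_jS^\x_{j+1}-(iS^\y_j)(iS^\y_{j+1})
 +\frac\lambda2(S^\z_j-S^\z_{j+1}+\psi_j)^2\Bigr\}+(D-\lambda)\sum_j(S^\z_j)^2 .
\]
Let $E(\psi)$ be its lowest eigenvalue. We must show that $E(\psi)\ge E(0)$.

Cut the ring through two opposite bonds, and identify the two halves by
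reflection. On a cut bond, group $\psi_j$ with the spin in the first half.
Then
\[
 H(\psi)=A\otimes1+1\otimes A'-\sum_iC_i\otimes C_i' ,
\]
where all matrices are real in the standard basis.
Let $\sum_as_au_a\otimes v_a$ be the Schmidt decomposition of a real ground
vector. Use $\sum_as_au_a\otimes u_a$ as a trial vector for
$A\otimes1+1\otimes A-\sum_iC_i\otimes C_i$, and $\sum_as_av_a\otimes v_a$
for the corresponding primed operator. The inequality
\[
 2\langle u_a,C_iu_b\rangle\langle v_a,C_i'v_b\rangle
 \le\langle u_a,C_iu_b\rangle^2+\langle v_a,C_i'v_b\rangle^2
\]
gives $2E(\psi)\ge E(\psi')+E(\psi'')$.
Here $\psi'$ and $\psi''$ vanish on the cut bonds, and are otherwise the odd
extensions of $\psi$ from the first and the second half.

The function $E$ attains its minimum, since it is independent of $\psi_j$
when $J_j=0$ and diverges with each of the other variables.
Choose a minimizer with as many vanishing entries as possible.
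If some $\psi_j\ne0$, cut through that bond.
Then $\psi'$ and $\psi''$ are both minimizers, and one of them has more
vanishing entries than $\psi$. Hence $\psi=0$.\hfill\rule{1.5mm}{3mm}

\section*{Sources of the argument and use of AI}
\addcontentsline{toc}{section}{Sources of the argument and use of AI}
The problem was suggested by \cite{TasakiEquiv}.
For classical Ising ferromagnets, vanishing magnetization is known to imply
uniqueness by correlation inequalities \cite{LML}, and Ruelle used the
Lee--Yang theorem to prove uniqueness in a nonzero field \cite{Ruelle}.
These are the precedents of Lemma~\ref{L:kink}.
Recovery maps have been used before to assemble states from pieces, for
example in \cite{BrandaoKastoryano}.
The use of a site-centered reflection to fix the sign of a twist expectation
comes from \cite{Tasaki2025}.

The proofs and the text were produced by Claude, an AI model.
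Theorems~\ref{T:main} and~\ref{T:index} involve no machine computation.

\end{document}
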